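\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{fact}{Fact}
\newtheorem{thm}[fact]{Theorem}
\newtheorem{prop}[fact]{Proposition}
\newtheorem{lem}[fact]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Av}{Av}

\title{A negative solution to the\\ nontrivial projection problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For all $k\ge3$ and $n\ge 2k$ we construct an $n$-dimensional normed space
on which every projection of rank and corank at least $k$ has norm at least
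$c(\log k/\log\log k)^{1/6}$. This settles the {\em Nontrivial Projection
Problem} in the negative. It also shows that the logarithmic factor in the
theorem of Szarek and Tomczak-Jaegermann is necessary, up to the value of
its exponent.
\end{abstract}

\section{Introduction and the main results}\label{intro}

Every normed space admits a projection of rank one and norm one. This paper
is about what happens when the rank and the corank are both required to be
large. The following question goes back to the ICM addresses of Pisier
(\cite{PiICM}, 1983) and Milman (\cite{Mi}, 1986); we take its name and
formulation from \cite{ST}.

\medskip\noindent{\bf The Nontrivial Projection Problem}\ \ {\sl Can one
find a constant $C$ and integers $k_n\to\infty$ so that each normed space of
dimension $n$ carries a projection of norm at most $C$, whose rank and
corank are both at least $k_n$?}

\medskip
Several obstructions have long been known. Pisier (\cite{PiActa}, 1983)
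built an infinite-dimensional space on which every finite rank projection
has norm of order at least $\sqrt{\rank P}$, matching the upper bound of
Kadets and Snobar \cite{KS}. In finite dimension, the random spaces of
Gluskin (\cite{Gl}, 1981) and Szarek (\cite{Sz}, 1983) rule out
$k_n\gg\sqrt{n\log n}$, but leave room for slowly growing $k_n$. For
projections of small corank, Kobos (\cite{Ko}, 2026) recently obtained
lower bounds that exceed $1$ and do not depend on the dimension.

On the positive side, Szarek and Tomczak-Jaegermann (\cite{ST}, 2008) proved
that every $n$-dimensional space has a projection $P$ with
\begin{equation}\label{STbound}
\|P\|\le C(1+\log k_n)^2,\qquad \min\{\rank P,\rank(I-P)\}\ge k_n,
\end{equation}
where $k_n$ is of order $\exp(\frac12\sqrt{\log n})$. The range of their
projection is close to an $\ell_p$-space with $p\in\{1,2,\infty\}$. They
observed that a power of the logarithm cannot be avoided {\em for such
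ranges}; their examples are the spaces $\ell_q^n$, which of course have
norm one projections of every rank.

More recently, the cotype-cotype conjecture was proved by OpenAI
(\cite{OA}, 2026). As explained in \cite{ST}, it implies that every sequence
of spaces with dimensions tending to infinity has a subsequence admitting
uniformly bounded projections of growing rank and corank. The bound,
however, depends on the sequence. Our main result is that no universal bound
exists.

\begin{thm}\label{main}
There is $c>0$ such that for all integers $k\ge3$ and $n\ge2k$ there exists
an $n$-dimensional real normed space $X$ with the following property. Every
projection $P$ on $X$ with $\min\{\rank P,\rank(I-P)\}\ge k$ satisfies
$$
\|P\|\ge c\left(\frac{\log k}{\log\log k}\right)^{1/6}.
$$
Moreover, $X$ is $C(\log k/\log\log k)^{1/6}$-isomorphic to a space with a
$1$-symmetric basis, and it is $D$-isomorphic to $\ell_q^n$, where
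$q\in[2,\infty)$ and $D$ depend only on $k$.
\end{thm}

\noindent{\bf Remarks} (a) The answer to the Problem is therefore negative.
More precisely, whatever the sequence $k_n\to\infty$, the exponent $2$ in
(\ref{STbound}) cannot be replaced by a number smaller than $1/6$, even if
the range of $P$ is unrestricted.\\
(b) The question from \cite{ST} on generalized Auerbach systems (splittings
into many subspaces of nearly equal dimensions with uniformly bounded
projections) has a negative answer too, since a positive one would solve
the Problem affirmatively.\\
(c) If the norm of $P$ is compared with its own rank rather than with $k_n$,
then, by \cite{OA}, any function tending to infinity can replace the
logarithmic bounds of \cite{ST}. By the Theorem, no bounded function can.
We discuss this in Section \ref{opt}. The proof of the Theorem does not use
\cite{OA}.

\medskip
The space $X$ is a random renorming of a lattice $Y$, which behaves like
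$\ell_q^n$, with $q$ large, on vectors of small support and like
$\ell_\infty^n$ on flat vectors. The proof has two parts.

\smallskip\noindent
(1) The range of a projection on $Y$ of large rank and of norm much smaller
than $\sqrt q$ almost contains many disjoint vectors of small support.\\
(2) To each suitably discretized vector $x$ of small support we attach a
flat vector $a(x)$, depending on $x$ in a nonlinear way. We then renorm $Y$
so that $x+a(x)$ is much shorter than $x$. A projection of rank at most
$n/2$ that fixes the vectors from (1) loses, on average, at least half of
$a(x)$, and hence has large norm.

\smallskip
Part (1) is a quantitative relative of the Kadec--Pe\l czy\'nski dichotomy
\cite{KP} and of the work of Johnson and Schechtman \cite{JS} on subspaces
of $L_1$; it starts from Lewis' change of density \cite{Le}. In part (2),
the idea of enlarging a lattice norm by functionals designed to produce
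cancellation is in the spirit of Maurey and Rosenthal \cite{MR}, and that of
shortening vectors by nonlinear corrections is suggested by Pisier's space.
We also borrow sampling by exponential clocks from computer science (see
\cite{Co}), and a Riesz product device akin to those used in estimates of
the $K$-convexity constant (cf.\ \cite{Bo}).

\section{Notation and preliminaries}\label{prelim}

All spaces are real, and $[n]=\{1,\dots,n\}$. We write $\|\cdot\|_q$ for the
norm of $\ell_q^n$, $B_q^n$ for its unit ball, $|\cdot|$ for the Euclidean
norm and $\la\cdot,\cdot\ra$ for the usual inner product. For an operator $P$
on $\R^n$, the symbols $\|P\|_q$, $\|P\|_Y$ and $\|P\|_X$ denote its norms
as an operator on $\ell_q^n$, $Y$ and $X$. The letters $c,C$ stand for
positive universal constants.

The construction depends on an integer $L$, which is always assumed to
exceed a suitable universal constant. We set
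$$
q=L^4,\quad p=\frac q{q-1},\quad m=L^2,\quad A=q^{2m},\quad
\Lambda=A^q,\quad \delta=\Lambda^{-4}.
$$
We shall use freely that $A$ dominates every fixed power of $L$, and that
$\Lambda$ dominates every fixed power of $A$ and of $q^q$. Throughout
Sections \ref{prelim}--\ref{random} we assume $n\ge\Lambda^{100}$, and we put
$\kappa=An^{-1/q}$ and $s=\lfloor\delta n\rfloor$.

Let $Y$ be $\R^n$ with the unit ball $B_q^n+\kappa B_\infty^n$. Its standard
basis is $1$-symmetric, and
\begin{equation}\label{Y}
\|z\|_Y\le\|z\|_q\le(1+A)\|z\|_Y,\qquad
\|z\|_{Y^*}=\|z\|_p+\kappa\|z\|_1 .
\end{equation}

Let $\cS$ be the set of all $x\in\R^n$ such that
$|x_i|^q=n_i/(n_1+\dots+n_n)$ for some nonnegative integers $n_i$ whose sum
lies between $1$ and $s$. The elements of $\cS$ are unit vectors in
$\ell_q^n$ with at most $s$ nonzero coordinates. The set $\cS$ is invariant
under changes of signs, and
\begin{equation}\label{cardS}
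|\cS|\le2^s\binom{n+s}{s}\le(4e/\delta)^{\delta n}.
\end{equation}
For $x\in\cS$ let $x^*=(\sgn(x_i)|x_i|^{q-1})_i$, so that
$\|x^*\|_p=\la x,x^*\ra=1$.

Our test vectors will come in the following families. Let $r$ be an integer
with $\Lambda^{100}\le r\le n$. An {\em $r$-system} consists of
$J=\lceil r^{1/8}\rceil$ vectors $x^1,\dots,x^J\in\cS$, whose supports are
disjoint and have total cardinality at most $8nr^{-1/8}$, and of a coloring
$\chi$ of the union of these supports with colors from $[r]$, such that
\begin{equation}\label{mass}
\sum_{i:\,\chi(i)=l}|x^h_i|^q\le r^{-2/5}\qquad(h\in[J],\ l\in[r]).
\end{equation}
For $\ep\in\{-1,1\}^r$, let $x^h_\ep\in\cS$ be obtained from $x^h$ by
multiplying each nonzero coordinate $x^h_i$ by $\ep_{\chi(i)}$. Given an
$r$-system and a function $f$ on $\cS$, we write
$$
\Av f(x)=\frac1J\sum_{h=1}^J\E_\ep f(x^h_\ep),
$$
where $\ep$ is uniformly distributed.

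Besides Khintchine's inequality, the only probabilistic tool we need is the
bounded differences inequality \cite{McD}.

\begin{fact}\label{mcd}
Let $Z$ be a function of $n$ independent random variables which changes by
at most $\gamma$ when one of them is changed. Then
$\PP(Z\ge\E Z+t)\le\exp(-2t^2/(n\gamma^2))$ for all $t>0$.
\end{fact}

\section{Proof of the Theorem}\label{proof}

The two parts of the argument are contained in the following Propositions,
which are proved in Sections \ref{structure} and \ref{random}.

\begin{prop}\label{sparse}
Let $P$ be a projection on $\R^n$ of rank $r\ge\Lambda^{100}$ with
$\|P\|_Y\le L^2/20$. Then there is an $r$-system for which
$\Av\|Px-x\|_q\le1/A$.
\end{prop}

\begin{prop}\label{maps}
There exist maps $a,b:\cS\to\R^n$ such that\\
{\rm (i)} $\|a(x)\|_\infty\le3\kappa$,
$\|b(x)\|_\infty\le\Lambda/(\kappa n)$ and $\kappa\|b(x)\|_1\le2$ for all
$x\in\cS$;\\
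{\rm (ii)} $|\la a(x),b(y)\ra-\la x,y^*\ra|\le3/L$ for all $x,y\in\cS$;\\
{\rm (iii)} for every projection $P$ of rank $r\ge\Lambda^{100}$ with
$\|P\|_q\le A^2$, and for every $r$-system,
$$
|\Av\la Pa(x),x^*\ra|\le\frac1L,\qquad
\Big|\Av\la Pa(x),b(x)\ra-\frac rn\Big|\le\frac3L .
$$
\end{prop}

We record some consequences of (i) alone. Since
$\|b\|_p\le\|b\|_1^{1/p}\|b\|_\infty^{1/q}$ and $\kappa n=An^{1/p}$, we have
\begin{equation}\label{ab}
\|a(x)\|_q\le3A,\qquad\|b(x)\|_p\le2,
\end{equation}
and, for every $R\subset[n]$ with $|R|\le\delta n$,
\begin{equation}\label{small}
\|a(x)1_R\|_q\le3A\delta^{1/q}=3A^{-3},\qquad
\|b(x)1_R\|_p\le\Lambda\delta^{1/p}/A\le\Lambda^{-1}.
\end{equation}
Taking for $R$ the support of an element of $\cS$, we get
\begin{equation}\label{cross}
|\la a(x),y^*\ra|\le3A^{-3},\qquad|\la x,b(y)\ra|\le\Lambda^{-1}
\qquad(x,y\in\cS).
\end{equation}

Let $X$ be $\R^n$ equipped with the norm
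$$
\|z\|_X=\max\Big\{\|z\|_Y,\ L\max_{y\in\cS}|\la z,y^*-b(y)\ra|\Big\}.
$$
For $y\in\cS$ we have $\|y^*\|_{Y^*}\le1+\kappa s^{1/q}\le2$ and
$\|b(y)\|_{Y^*}\le4$. Hence
\begin{equation}\label{XY}
\|z\|_Y\le\|z\|_X\le6L\|z\|_Y .
\end{equation}
Next, (i) gives $\|x+a(x)\|_Y\le3$, while (ii) and (\ref{cross}) give
$|\la x+a(x),y^*-b(y)\ra|\le4/L$ for all $x,y\in\cS$. Therefore
\begin{equation}\label{pair}
\|x+a(x)\|_X\le4,\qquad\|x^*-b(x)\|_{X^*}\le1/L\qquad(x\in\cS).
\end{equation}

Suppose that $P$ is a projection of rank $r\in[\Lambda^{100},n/2]$ with
$\|P\|_X\le L/120$. By (\ref{XY}) and (\ref{Y}), $\|P\|_Y\le L^2/20$ and
$\|P\|_q\le A^2$. Take the $r$-system given by Proposition \ref{sparse} and
consider
$$
\Delta=\Av\la P(x+a(x)),x^*-b(x)\ra .
$$
By (\ref{pair}), $\Delta\le4\|P\|_X/L\le1/30$. On the other hand,
$\|x^*-b(x)\|_p\le3$, and so by (\ref{cross})
$$
\Av\la Px,x^*-b(x)\ra\ge1-\Lambda^{-1}-3/A\ge1-1/L .
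$$
Together with (iii), this yields
$$
\Delta\ge1-\frac rn-\frac5L\ge\frac12-\frac5L,
$$
a contradiction. Applying what we have shown to $P$ or to $I-P$, we conclude
that every projection whose rank and corank are at least $\Lambda^{100}$
satisfies $\|P\|_X\ge L/120-1$.

It remains to note that $\Lambda^{100}=\exp(800L^6\log L)$. For large $k$,
let $L$ be the largest integer for which this number is at most $k$. Then
$L$ is of order $(\log k/\log\log k)^{1/6}$, which gives the lower bound.
The last sentence of the Theorem follows from (\ref{XY}) and (\ref{Y}). For
the remaining bounded range of $k$ one can take $X=\ell_2^n$ and adjust the
constants.

\section{Proof of Proposition \ref{sparse}}\label{structure}

Let $E$ be the range of $P$, and let $(P_{ij})$ be its matrix. As above,
$\|P\|_q\le A^2$.

\medskip\noindent{\bf Step 1. A change of density.}
Let $\Theta(t)=(t-\kappa)_+^q+\Lambda^{-1}t^q$ for $t\ge0$. A linear map
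$u:\R^r\to E$ has the form $uv=(\la u_i,v\ra)_{i\le n}$ with $u_i\in\R^r$.
Among those with $\sum_i\Theta(|u_i|)\le1$, choose one maximizing
$|\det u|$, computed with respect to a fixed basis of $E$. Then $u$ is
invertible and $\sum_i\Theta(|u_i|)=1$. Write $u_i=S_i\xi_i$ with $S_i\ge0$
and $|\xi_i|=1$, and set
$$
Z=\sum_iS_i\Theta'(S_i),\qquad S_i^*=\Theta'(S_i)/Z,\qquad
\mu_i=S_iS_i^* .
$$
Thus $\mu$ is a probability measure on $[n]$. Lagrange's rule, applied to
the perturbations $u(I+tH)$, shows that $\sum_i\mu_i\,\xi_i\otimes\xi_i$ is
a multiple of the identity. Taking traces, we get
\begin{equation}\label{iso}
\sum_i\mu_i\la\xi_i,v\ra\xi_i=v/r\qquad(v\in\R^r).
\end{equation}
We claim that
\begin{equation}\label{lewis}
\|S\|_Y\le1,\quad\|S\|_q^q\le\Lambda,\quad\|S^*\|_p\le2,\quad
\kappa\|S^*\|_1\le1,\quad S_i^q\le2\Lambda^2\mu_i .
\end{equation}
The first two bounds follow from $\sum_i\Theta(S_i)=1$. By convexity of
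$\Theta$, any $z$ with $\sum_i\Theta(|z_i|)\le1$ satisfies
$\sum_i\Theta'(S_i)(|z_i|-S_i)\le0$, that is, $\sum_iS_i^*|z_i|\le1$. This
applies to all $z\in\frac12B_q^n$ and to $z=(\kappa,\dots,\kappa)$, which
gives the next two bounds. Finally,
$q\Lambda^{-1}t^q\le t\Theta'(t)\le2qt^q$. Hence $Z\le2q\Lambda$, and the
last bound follows.

Put $\rho_{ij}=\la\xi_i,\xi_j\ra$ and
$z_i=u\xi_i=(S_j\rho_{ij})_{j\le n}\in E$. By (\ref{iso}) and (\ref{lewis}),
\begin{equation}\label{upper}
\sum_i\mu_i\rho_{ij}^2=\frac1r\quad\mbox{for all }j,\qquad
r\|z_i\|_q^q\le r\sum_jS_j^q\rho_{ij}^2\le2\Lambda^2\quad\mbox{for all }i .
\end{equation}

\medskip\noindent{\bf Step 2. Many of the $z_i$ nearly attain this bound.}
Let $\Pi_{ij}=S_i^*P_{ij}S_j$. Since $Pu=u$, we have
$\sum_jP_{ij}S_j\xi_j=S_i\xi_i$, and so $\sum_{i,j}\Pi_{ij}\rho_{ij}=1$.
Let $g$ be a standard Gaussian vector in $\R^r$, let $T=\sqrt{q-1}$, and
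define random vectors $f,f'\in\R^n$ by
$$
f_j=S_j\sin\la g,\xi_j\ra,\qquad
f'_i=S_i^*\exp(T\la g,\xi_i\ra-T^2/2).
$$
Shifting $g$ by $T\xi_i$, we find that
$$
\E\la Pf,f'\ra=e^{-1/2}\sum_{i,j}\Pi_{ij}\sin(T\rho_{ij}).
$$
Now $\|f\|_Y\le1$ and
$$
\E\|f'\|_{Y^*}\le e^{(p-1)T^2/2}\|S^*\|_p+\kappa\|S^*\|_1\le2\sqrt e+1 .
$$
Consequently $|\sum\Pi_{ij}\sin(T\rho_{ij})|\le8\|P\|_Y\le T/2$. As
$\sum\Pi_{ij}T\rho_{ij}=T$ and $|t-\sin t|\le|t|^3/6$, it follows that
\begin{equation}\label{cubic}
\sum_{i,j}|\Pi_{ij}|\,|\rho_{ij}|^3\ge3/T^2\ge3/q .
\end{equation}

The columns of $P$ lie in $E$, so $P_{ij}=S_i\la\xi_i,v_j\ra$ for some
$v_j\in\R^r$, and $\Pi_{ij}=\mu_i\la\xi_i,v_j\ra S_j$. By (\ref{iso}), the
transpose of $P$ maps $(S_i^*\la\xi_i,g\ra)_i$ to $(\la v_j,g\ra/r)_j$.
Taking $p$-th moments of the $\ell_p^n$-norms gives
$$
\Big(\sum_j(|v_j|/r)^p\Big)^{1/p}\le\|P\|_q\|S^*\|_p\le2A^2 .
$$
Let $Q_j=r\sum_i\mu_i\rho_{ij}^6\in[0,1]$. By the Cauchy--Schwarz inequality
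and (\ref{iso}),
$$
\sum_i|\Pi_{ij}|\,|\rho_{ij}|^3\le(|v_j|/r)\,S_jQ_j^{1/2}.
$$
Thus (\ref{cubic}) and H\"older's inequality imply
$$
\sum_jS_j^qQ_j^{q/2}\ge\Big(\frac3{2qA^2}\Big)^q\ge\Lambda^{-3}.
$$
For fixed $j$ the numbers $r\mu_i\rho_{ij}^2$ sum to $1$, so Jensen's
inequality gives
$Q_j^{q/2}\le Q_j^{(q-2)/4}\le r\sum_i\mu_i|\rho_{ij}|^q$. Therefore
$\sum_i\mu_i\,r\|z_i\|_q^q\ge\Lambda^{-3}$. In view of (\ref{upper}), the set
$$
\Gamma=\{i:\ r\|z_i\|_q^q\ge\Lambda^{-4}\}
$$
satisfies $\mu(\Gamma)\ge\Lambda^{-6}$.

\medskip\noindent{\bf Step 3. Passing to disjoint vectors.}
Let $d=\lceil r^{1/2}\rceil$, $G=\lceil r^{1/4}\rceil$ and
$K=Gd\le4r^{3/4}$. Choose $i_1,\dots,i_K$ independently according to $\mu$
conditioned on $\Gamma$. Assign each coordinate $j$ to one index $l\in[K]$
for which $|\rho_{i_lj}|$ is largest. Let $y_l$ be the restriction of
$z_{i_l}$ to the coordinates assigned to $l$, and let $w_l=z_{i_l}-y_l$. The
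vectors $y_l$ have disjoint supports.

Fix $j$ and put $U_l=\rho_{i_lj}^2$ and $U=\sum_lU_l-\max_lU_l$, so that
$\sum_lw_l(j)^2=S_j^2U$. The $U_l$ are independent, take values in $[0,1]$,
and by (\ref{upper}) satisfy $\sum_l\E U_l\le t:=K\Lambda^6/r\le1$. Moreover,
$$
U^2\le\sum_{l\ne l'}U_lU_{l'},\qquad
U^{q/2-2}\le q^q\exp\Big(\sum_lU_l\Big).
$$
Using independence and $\E e^{U_l}\le\exp((e-1)\E U_l)$, we obtain
$\E U^{q/2}\le e^4q^qt^2\le\Lambda t^2$. Since $\sum_jS_j^q\le\Lambda$, we
can fix $i_1,\dots,i_K\in\Gamma$ so that
\begin{equation}\label{overlap}
\Big\|\Big(\sum_{l\le K}w_l^2\Big)^{1/2}\Big\|_q^q\le\Lambda^{14}K^2/r^2 .
\end{equation}

Split $[K]$ into $G$ groups of size $d$. For a group $H$ put
$W_H=\|(\sum_{l\in H}w_l^2)^{1/2}\|_q$. The sum of the numbers $W_H^q$ is at
most the left side of (\ref{overlap}). By Markov's inequality, applied twice,
at least $G/4\ge J$ groups satisfy both
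$$
W_H^q\le\frac{2\Lambda^{14}K^2}{Gr^2}\qquad\mbox{and}\qquad
\Big|\bigcup_{l\in H}\supp y_l\Big|\le\frac{4n}G .
$$
Select $J$ such groups. Each of them will provide one vector of the system.
The total size of the supports will then be at most $4nJ/G\le8nr^{-1/8}$,
as required.

Let $H$ be a selected group and let $N_0=(\Lambda^{-4}d/r)^{1/q}$. Then
$$
(W_H/N_0)^q\le2\Lambda^{18}K/r\le\Lambda^{-6},
$$
so $W_H\le A^{-6}N_0$. We also have
$\sum_{l\in H}\|z_{i_l}\|_q^q\ge N_0^q$ and
$\sum_{l\in H}\|w_l\|_q^q\le W_H^q$. Hence
$N:=\|\sum_{l\in H}y_l\|_q\ge N_0/2$. Let $y=N^{-1}\sum_{l\in H}y_l$.
Identify $H$ with $[d]\subset[r]$, and give the support of $y_l$ the color
$l$. By (\ref{upper}), the sum of $|y(i)|^q$ over any one color is at most
$2\Lambda^2/(rN^q)\le\Lambda^7r^{-1/2}$. If
$y_\ep=N^{-1}\sum_{l\in H}\ep_ly_l$, then Khintchine's inequality gives
\begin{equation}\label{dist}
\E_\ep\Big\|y_\ep-N^{-1}\sum_{l\in H}\ep_lz_{i_l}\Big\|_q
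\le\sqrt q\,W_H/N\le2\sqrt q\,A^{-6}.
\end{equation}

Finally, we round $y$ to an element of $\cS$. Put
$n_i=\lfloor s|y(i)|^q\rfloor$ and $y'(i)=\sgn(y(i))(n_i/s)^{1/q}$. Then
$$
\|y-y'\|_q^q\le1-\|y'\|_q^q\le|\supp y|/s\le8\Lambda^4r^{-1/4}
\le\Lambda^{-6}.
$$
So $x=y'/\|y'\|_q$ belongs to $\cS$ and satisfies $\|x-y\|_q\le2A^{-6}$. It
also satisfies (\ref{mass}), because $2\Lambda^7r^{-1/2}\le r^{-2/5}$. By
(\ref{dist}), the average $\ell_q^n$-distance from $x_\ep$ to $E$ is at most
$A^{-5}$. Hence
$$
\E_\ep\|Px_\ep-x_\ep\|_q\le(1+A^2)A^{-5}\le1/A,
$$
and the Proposition follows.

\section{Proof of Proposition \ref{maps}}\label{random}

We first represent the pairing $\la x,y^*\ra$, approximately, by bounded
random variables that depend on a single randomly chosen coordinate.

Let $(\tau_\nu)_{\nu\le n}$ be standard exponential variables and
$(\sigma_\nu)_{\nu\le n}$ symmetric signs, all independent. For $x\in\cS$ let
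$\tau(x)=\min_{\nu\in\supp x}\tau_\nu/|x_\nu|^q$, and let $\iota(x)$ be the
almost surely unique index attaining the minimum. By the basic properties of
exponential variables, $\tau(x)$ is standard exponential and independent of
$\iota(x)$, and $\PP(\iota(x)=\nu)=|x_\nu|^q$. Moreover, given $\iota(x)$ and
$\tau(x)$, each $\tau_\nu$ with $\nu\ne\iota(x)$ is stochastically at least
as large as a standard exponential variable. Put $\lambda=q^{-q-1}$ and
$$
\alpha(x)=\sigma_{\iota(x)}\sgn(x_{\iota(x)})
\min\{2,(\lambda/\tau(x))^{1/q}\}.
$$
Let $\beta(x)$ be the indicator of the event
$$
\mathcal A(x)=\{\lambda\le\tau(x)\le2\lambda,\
\sigma_{\iota(x)}=\sgn x_{\iota(x)}\}
$$
divided by the probability of this event, which is at least $\lambda/4$.
Thus $|\alpha(x)|\le2$, $0\le\beta(x)\le4/\lambda$ and $\E\beta(x)=1$.

\begin{lem}\label{sample}
For all $x,y\in\cS$ we have $|\E\,\alpha(x)\beta(y)-\la x,y^*\ra|\le8/q$.
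\end{lem}

\noindent{\em Proof.} The expectation in question is the mean of $\alpha(x)$
given $\mathcal A(y)$, and we work with this conditional law. Let
$V_\nu=\sigma_\nu x_\nu(\lambda/\tau_\nu)^{1/q}$, and let $\phi$ denote
truncation to $[-2,2]$. Then $\alpha(x)=\phi(V_{\iota(x)})$, and
$\iota(x)$ maximizes $|V_\nu|$. On $\mathcal A(y)$,
$$
V:=V_{\iota(y)}=\frac{x_{\iota(y)}}{y_{\iota(y)}}
\Big(\frac\lambda{\tau(y)}\Big)^{1/q}.
$$
The two factors are independent, and the second lies in $[2^{-1/q},1]$.
Since $\iota(y)$ still has the law $(|y_\nu|^q)_\nu$, we get
$|\E V-\la x,y^*\ra|\le1/q$ and $\E|V|^q\le1$. The latter gives
$\E|V-\phi(V)|\le2^{1-q}\le1/q$.

The probability that $|V_\nu|>1/q$ for some $\nu\ne\iota(y)$ is at most
$\sum_\nu\lambda q^q|x_\nu|^q=1/q$. Outside this event, either
$\iota(x)=\iota(y)$ or $|V|\le|V_{\iota(x)}|\le1/q$; in both cases
$|\alpha(x)-\phi(V)|\le2/q$. Hence $\E|\alpha(x)-\phi(V)|\le6/q$, and the
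Lemma follows. \hfill$\Box$

\medskip\noindent{\bf Step 1. Removing the linear part.}
Consider the real multilinear polynomial
$$
\Phi(t_1,\dots,t_m)=\frac1m\sum_{l=1}^mt_l
-\frac1L\,{\rm Im}\prod_{l=1}^m\Big(1+\frac{\sqrt{-1}\,t_l}L\Big).
$$
Because $m=L^2$, the linear terms cancel, so {\em every monomial of $\Phi$
has degree at least $3$}. The modulus of the product is at most
$\exp(\max_lt_l^2/2)$. Therefore $|\Phi|\le3$ on $[-2,2]^m$, and
$|\Phi(t,\dots,t)-t|\le e^{t^2/2}/L$.

Let $\omega$ consist of $m$ independent copies of the family
$(\tau_\nu,\sigma_\nu)_\nu$. Denote by $\iota_l,\alpha_l,\beta_l$ the
variables built from the $l$-th copy, and set
$$
F(x,\omega)=\Phi(\alpha_1(x),\dots,\alpha_m(x)),\qquad
B(x,\omega)=\beta_1(x)\cdots\beta_m(x).
$$
Then $|F|\le3$, $0\le B\le(4/\lambda)^m\le\Lambda$ and $\E B=1$. By
multilinearity, $\E F(x,\omega)B(y,\omega)=\Phi(t,\dots,t)$ with
$t=\E\,\alpha(x)\beta(y)$. Lemma \ref{sample} now gives
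\begin{equation}\label{kernel}
|\E F(x,\omega)B(y,\omega)-\la x,y^*\ra|\le2/L\qquad(x,y\in\cS).
\end{equation}

\medskip\noindent{\bf Step 2. The maps $a$ and $b$.}
Let $\omega_1,\dots,\omega_n$ be independent copies of $\omega$, and define
$$
a(x)=\kappa\,\big(F(x,\omega_i)\big)_{i\le n},\qquad
b(x)=\frac1{\kappa n}\big(B(x,\omega_i)\big)_{i\le n}.
$$
The first two bounds in (i) always hold. Fix $x,y\in\cS$. By Fact \ref{mcd}
and (\ref{kernel}), the probability that the third bound in (i) or the bound
in (ii) fails is at most $3\exp(-\Lambda^{-3}n)$. By (\ref{cardS}),
$\log|\cS|\le n\Lambda^{-4}\log(4e\Lambda^4)$. So (i) and (ii) hold for all
$x,y\in\cS$ with probability greater than $3/4$.

\medskip\noindent{\bf Step 3. Two properties of all systems.}
Fix an $r$-system and $h\in[J]$. To each $i\in[n]$ we associate the $m$
colors $\chi(\iota_l(x^h))$, $l\le m$, computed from $\omega_i$. They are
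independent, and by (\ref{mass}) each takes any given value with probability
at most $r^{-2/5}$. Call $i$ {\em regular} if its $m$ colors are distinct.
Call two different indices {\em linked} if they have at least three distinct
colors in common. Then $i$ is irregular with probability at most
$m^2r^{-2/5}$, and two given indices are linked with probability at most
$m^6r^{-6/5}$. By Markov's inequality, $i$ is linked to more than
$nr^{-11/10}$ indices with probability at most $m^6r^{-1/10}$.

Let $R_h\subset[n]$ be a set of least cardinality such that every
$i\notin R_h$ is regular and is linked to at most $nr^{-11/10}$ indices
outside $R_h$. The preceding estimates show that
$\E|R_h|\le2m^6r^{-1/10}n\le\delta n/2$. Changing one $\omega_i$ changes
$|R_h|$ by at most $1$, since $i$ can always be added to the set. By Fact
\ref{mcd}, the inequality
\begin{equation}\label{R}
|R_h|\le\delta n
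\end{equation}
fails with probability at most $\exp(-\Lambda^{-8}n/2)$.

Next, let
$$
\psi_h(\omega)=\E_\ep F(x^h_\ep,\omega)B(x^h_\ep,\omega),\qquad
\psi=\frac1J\sum_h\psi_h,\qquad\bar\psi=\E\psi .
$$
By (\ref{kernel}), $|\bar\psi-1|\le2/L$. The variables $\psi_h$ are bounded
by $3\Lambda$. They are independent, because $\psi_h$ involves only those
$\tau_\nu,\sigma_\nu$ for which $\nu\in\supp x^h$. Hence
$\E|\psi-\bar\psi|\le3\Lambda/\sqrt J\le\Lambda^{-1}/2$. By Fact \ref{mcd}
again,
\begin{equation}\label{diag}
\frac1n\sum_{i=1}^n|\psi(\omega_i)-\bar\psi|\le\Lambda^{-1}
\end{equation}
fails with probability at most $\exp(-\Lambda^{-4}n/72)$.

We now count the $r$-systems. Let $t=\lfloor8nr^{-1/8}\rfloor$, so that
$n/t\le r^{1/8}$. A system is determined by a $t$-element subset of $[n]$
containing all the supports, together with the following data for each
element $i$ of this subset: an index $h$, a color, a sign, and the integer
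$n_i$ from the definition of $\cS$. These integers add up to at most $Jn$.
So the number of $r$-systems does not exceed
$$
\binom nt(2Jr)^t\binom{Jn+t}t\le r^{2t}\le\exp(nr^{-1/10})
\le\exp(\Lambda^{-10}n).
$$
There are at most $n$ values of $r$ and of $h$, and $n\ge\Lambda^{100}$.
Thus, with probability greater than $3/4$, both (\ref{R}) and (\ref{diag})
hold for all $r$, all $r$-systems and all $h$. We fix
$\omega_1,\dots,\omega_n$ for which this is the case and for which (i) and
(ii) hold. Note that this choice does not involve any projection.

\medskip\noindent{\bf Step 4. Verification of (iii).}
Let a projection $P$ and an $r$-system be as in (iii). Fix $h$, write
$x_\ep=x^h_\ep$, and let $a'_\ep$ and $b'_\ep$ be the restrictions of
$a(x_\ep)$ and $b(x_\ep)$ to the complement of $R_h$. By (\ref{R}),
(\ref{ab}) and (\ref{small}), passing to these restrictions changes each of
$\la Pa(x_\ep),x_\ep^*\ra$ and $\la Pa(x_\ep),b(x_\ep)\ra$ by at most $C/A$.

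The indices $\iota_l(x_\ep)$ do not depend on $\ep$. The variable
$\alpha_l(x_\ep)$ is $\alpha_l(x^h)$ multiplied by the sign that $\ep$ gives
to the color of $\iota_l(x^h)$, and $\beta_l(x_\ep)$ depends on $\ep$ only
through that sign. Consequently, for regular $i$, the function
$\ep\mapsto F(x_\ep,\omega_i)$ is a combination of Walsh monomials of degree
at least $3$, involving only the colors of $i$. Since $x_\ep^*$ is linear in
$\ep$, we get $\E_\ep\la Pa'_\ep,x_\ep^*\ra=0$. This proves the first
estimate in (iii).

For the second, note that $B(x_\ep,\omega_j)$ depends only on the signs of
the colors of $j$. Hence, if $i$ is regular and $j\ne i$ is not linked to
$i$, then $\E_\ep F(x_\ep,\omega_i)B(x_\ep,\omega_j)=0$. It follows that
\begin{equation}\label{trace}
\E_\ep\la Pa'_\ep,b'_\ep\ra
=\frac1n\sum_{i\notin R_h}P_{ii}\,\psi_h(\omega_i)+\tr(PM),
\end{equation}
where $M_{ij}=n^{-1}\E_\ep F(x_\ep,\omega_i)B(x_\ep,\omega_j)$ if
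$i,j\notin R_h$ are linked, and $M_{ij}=0$ otherwise. All row and column
sums of $(|M_{ij}|)$ are at most $3\Lambda r^{-11/10}$, and so the same bound
holds for $\|M\|_q$. The operator $PM$ has at most $r$ nonzero eigenvalues.
Therefore
$$
|\tr(PM)|\le r\|P\|_q\|M\|_q\le3A^2\Lambda r^{-1/10}\le1/A .
$$
Since $|P_{ii}|\le A^2$, extending the sum in (\ref{trace}) to all
$i\in[n]$ changes that term by at most $3A^2\Lambda\delta\le1/A$. Averaging
over $h$, and using (\ref{diag}) and $\tr P=r$, we arrive at
$$
\Big|\Av\la Pa(x),b(x)\ra-\bar\psi\,\frac rn\Big|\le\frac CA .
$$
As $|\bar\psi-1|\le2/L$, the proof is complete.

\section{Near optimality, and bounds in terms of the rank}\label{opt}

Let $\pi(n,k)$ be the least number such that every $n$-dimensional space has
a projection of norm at most $\pi(n,k)$ with rank and corank at least $k$.
For the sequence $k_n$ of \cite{ST} and large $n$, Theorem \ref{main} and
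(\ref{STbound}) give
$$
c\,\frac{(\log n)^{1/12}}{(\log\log n)^{1/6}}\le\pi(n,k_n)\le C\log n .
$$
So the true order of $\pi(n,k_n)$ lies between two powers of $\log n$. We
have not determined the right exponent, nor whether $\sup_n\pi(n,k)$ is
bounded by a power of $\log k$. For the spaces constructed here the Theorem
is sharp: by (\ref{XY}), all their coordinate projections have norm at most
$6L$.

We finish with Remark (c). It is noted in \cite{ST} that one can always find
a projection of growing rank with
$\|P\|\le C\log(\rank P)\log\log(\rank P)$. The final form of this statement
is as follows. Its positive half is a direct consequence of \cite{OA}, along
the lines anticipated in \cite{ST}; the new half is the negative one.

\begin{prop}\label{rankform}
For a nondecreasing function $\varphi:\N\to[2,\infty)$, the following are
equivalent.\\
{\rm (i)} $\varphi$ is unbounded.\\
{\rm (ii)} There is a sequence $k_n\to\infty$ such that every normed space of
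dimension $n\ge2$ has a projection $P$ with $k_n\le\rank P\le n/2$ and
$\|P\|\le\varphi(\rank P)$.
\end{prop}

We use three known results, due respectively to Maurey and Pisier \cite{MP},
to OpenAI (the uniform version of the main theorem of \cite{OA}), and to
Figiel and Tomczak-Jaegermann \cite{FT}. Here $K(X)$ is the $K$-convexity
constant of a finite-dimensional space $X$.

\begin{fact}\label{known}
{\rm 1.} If $X$ has no subspace $2$-isomorphic to $\ell_\infty^k$, then it
has a finite cotype, with exponent and constant depending only on $k$.\\
{\rm 2.} $K(X)$ is bounded by a function of the cotype exponents and
constants of $X$ and $X^*$.\\
{\rm 3.} For each $K$ there is $D(K)$ such that, for every $d$, each $X$ with
$K(X)\le K$ and with dimension large enough in terms of $K$ and $d$ has a
projection of rank $d$ and norm at most $D(K)$.
\end{fact}

\noindent{\em Proof of Proposition \ref{rankform}.} Theorem \ref{main} shows
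that (ii) implies (i). Conversely, assume (i) and fix $k$. If $X$ or $X^*$
has a subspace $2$-isomorphic to $\ell_\infty^k$, then the Hahn--Banach
theorem and duality give a projection on $X$ of rank $k$ and norm at most
$2$. Otherwise, by parts 1 and 2 of Fact \ref{known}, $K(X)\le K$ for some
$K$ depending only on $k$. Choose $d\ge k$ with $\varphi(d)\ge D(K)$ and
apply part 3. In both cases, once $\dim X$ exceeds a threshold depending only
on $k$ and $\varphi$, we obtain a projection with
$k\le\rank P\le\frac12\dim X$ and $\|P\|\le\varphi(\rank P)$. Letting $k$
grow slowly enough with the dimension, starting from the trivial value
$k=1$, gives (ii). \hfill$\Box$

\end{document}
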